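\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\K}{\mathbf K}
\newcommand{\E}{\mathbf E}
\newcommand{\bC}{\mathbf C}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\ds}{\,\mathrm ds}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\allowdisplaybreaks

\begin{document}
\begin{center}
\LARGE Sharp-interface limit of a PDE system describing phase separation and damage processes with phase-dependent elasticity
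\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the limit of vanishing interface width in a Cahn--Hilliard system coupled with elasticity and unidirectional damage. The two phases may have different stiffness. We prove that suitable weak solutions converge, globally in time, to solutions of a Mullins--Sekerka problem whose Gibbs--Thomson law contains Eshelby's tensor. Neither smoothness of the limit nor convergence of the energies is assumed. The main step is a quantization theorem, valid in every dimension: diffuse interfaces converge to integral varifolds if the driving force, and a stress balancing the capillary stress, are bounded in $L^q$ for some $q>1$. This theorem also extends the solution of the modified De Giorgi conjecture on the Willmore functional from dimensions two and three to all dimensions.
\end{abstract}

\noindent{\it AMS Subject classifications:} 35B25, 35K55, 49Q15, 49Q20, 74A45, 74N20, 82C26.\\[1mm]
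{\it Keywords:} Cahn--Larch\'e system, damage, sharp-interface limit, Gibbs--Thomson law, integral varifolds.

\section{Introduction}

The ageing of a solder alloy results from the interplay of phase separation, elastic stresses and damage. Heinemann and Kraus proposed a phase-field system for these effects. Weak solutions were constructed in \cite{HK11,HK13,BHKS15} for a quasi-static balance of forces and in \cite{HK15} in the presence of inertia. In such models the phase boundaries are layers of small width $\ep$. They stand for sharp interfaces driven by curvature and by elastic configurational forces. It is therefore a basic question whether the solutions converge, as $\ep\searrow0$, to solutions of the corresponding free boundary problem. Since coarsening proceeds through topological changes, the answer should not rely on a smooth limit.

For the Cahn--Hilliard equation alone, Chen \cite{Che96} proved global convergence to varifold solutions of the Mullins--Sekerka problem. Such varifolds could a priori be diffuse. That the limit interfaces are rectifiable with integer multiplicity was shown by Hutchinson and Tonegawa \cite{HT00} for constant chemical potentials, and in \cite{Ton05,RT08} for chemical potentials bounded in $W^{1,s}$ with $s>n/2$. R\"oger and Sch\"atzle \cite{RS06} obtained the same conclusion for $n=2,3$ under a bound on the diffuse Willmore energy.

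Less is known in the presence of elasticity. The limit problem was derived formally in \cite{LLJ98}, and minimizers were treated in \cite{Gar08}. Garcke and Kwak \cite{GK06} carried Chen's method over to the Cahn--Larch\'e system, and Abels and Schaubeck \cite{AS15} proved convergence as long as the limit is smooth. Both convergence results concern homogeneous elasticity, that is, phases of equal stiffness. If the stiffness depends on the phase, the elastic driving force is quadratic in the strain. It is then bounded only in $L^q$ with $q$ close to $1$, whereas Chen's estimate of the discrepancy uses $L^2$. Moreover, the elastic driving force is of order one in the bulk and jumps across the interface. Hence the integrality theorems above do not apply even in the homogeneous case.

This paper removes both obstacles. Theorem \ref{thm:main} establishes the global sharp-interface limit for phase-dependent stiffness and mobility, including damage. Corollary \ref{cor:inertia} covers the system of \cite{HK15} when the inertia vanishes fast enough. Both rest on Theorem \ref{thm:quant}, which proves equipartition of energy and integrality under $L^q$-bounds for any $q>1$ and in any dimension. A further consequence is the modified De Giorgi conjecture in all dimensions (Corollary \ref{cor:DG}). To our knowledge, these results are new.

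The proof first replaces the concentration by a bounded smooth function, at the cost of an error which is a power of $\ep$ in the energy norm. To this function we apply Modica's gradient bound \cite{Mod85} in the perturbed form used in \cite{Che96,HT00}. The resulting rate gives a monotonicity formula at most points, and equipartition follows as in Ilmanen \cite{Ilm93}. Integrality is obtained from Allard's strong constancy argument \cite{All86}, see also \cite{DDG18}, which tolerates stress errors that are small only in $L^1$.

The results have the following limitations. Inertia of fixed size is not covered. The Gibbs--Thomson law is obtained in the interior of the body. Interfaces of higher multiplicity, and their oscillation in time, are not excluded. If the stiffness depends on both phase and damage, the exponent of the damage gradient has to be large. Finally, for $n=3$ and a large stiffness contrast we assume that the solutions satisfy the identity for domain variations; in the other cases we prove it.

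\subsection{Energies and evolutionary equations}

The unknowns are the concentration $c$, the displacement $u$ with strain $e(u)$, the damage variable $z$ and the chemical potential $\mu$. The free energy is $\int_\Omega\phi_\ep(c)\dx+\mathcal E_{\rm b}$ with
\[
\phi_\ep(c):=\frac\ep2|\nabla c|^2+\frac1\ep\Psi(c),\qquad
\mathcal E_{\rm b}:=\int_\Omega\Big(W(c,e(u),z)+\frac1p|\nabla z|^p+f(z)\Big)\dx ,
\]
where $\Psi(c)=\frac14(1-c^2)^2$. The evolution is given by
\begin{subequations}\label{eq:PDE}
\begin{align}
&\textit{diffusion:}&&c_t=\di(m(c,z)\nabla\mu),\\
&&&\mu=-\ep\Delta c+\ep^{-1}\Psi'(c)+W_{,c},\label{eq:PDEmu}\\
&\textit{balance of forces:}&&\rho\,u_{tt}-\di W_{,e}=0,\\
&\textit{damage evolution:}&&0\in z_t-\Delta_pz+W_{,z}+f'(z)+\partial I_{[0,\infty)}(z)+\partial I_{(-\infty,0]}(z_t).
\end{align}
\end{subequations}
We prescribe $u=b$ on $\Gamma_{\rm D}\subseteq\partial\Omega$ and impose natural boundary conditions otherwise. Except in Corollary \ref{cor:inertia}, we take $\rho=0$.

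In the formal limit, $c$ takes the values $\pm1$ and \eqref{eq:PDEmu} is replaced by the Gibbs--Thomson law
\begin{equation}\label{eq:GTclassical}
2\mu=\sigma\kappa+\nu\cdot(\E^+-\E^-)\nu,\qquad \E:=W\,I-(\nabla u)^TW_{,e},
\end{equation}
on the interface. Here $\sigma=\int_{-1}^1\sqrt{2\Psi}\ds$, $\nu$ is the outer normal of $\{c=1\}$, $\kappa$ is the surface divergence of $\nu$, and $\E^\pm$ are the traces of Eshelby's tensor from the two phases.

Section \ref{sec:ass} collects the assumptions, Section \ref{sec:main} states the results, and Section \ref{sec:proofs} contains the proofs.

\section{Notation and assumptions}\label{sec:ass}

The \emph{discrepancy} and the \emph{capillary stress} of a function $c$ are
\[
\xi_\ep(c):=\frac\ep2|\nabla c|^2-\frac1\ep\Psi(c),\qquad
\K_\ep(c):=\phi_\ep(c)\,I-\ep\nabla c\otimes\nabla c .
\]
Thus $\tr\K_\ep=(n-1)\phi_\ep-\xi_\ep$. The symbol $\ep$ always runs through a sequence tending to $0$.

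An \emph{integral varifold} $V$ consists of a countably $(n-1)$-rectifiable set $M$ with normal $\nu$ and a locally $\Hn$-integrable multiplicity $\theta:M\to\{1,2,\dots\}$, which we extend by zero. We put
\[
\|V\|:=\theta\,\Hn\llcorner M,\qquad \K[V]:=\sigma(I-\nu\otimes\nu)\|V\|.
\]
We call $V$ \emph{compatible} with a $\{\pm1\}$-valued $BV$-function $c$ if, up to $\Hn$-null sets, $\theta$ is odd on the jump set $J_c$ and even elsewhere.

For the evolution problem, let $\Omega\subseteq\R^n$, $n\in\{2,3\}$, be a bounded Lipschitz domain and $\Omega_T:=\Omega\times(0,T)$. Let $\Hn(\Gamma_{\rm D})>0$, $b\in H^1(\Omega;\R^n)$ and $p>n$. We assume that $f\in C^1([0,1])$ is non-negative, and that $m\in C(\R\times[0,1])$ lies between two positive constants. The elastic energy density is
\[
W(c,e,z)=\tfrac12\bC(c,z)(e-c\hat e):(e-c\hat e),\qquad \hat e\in\R^{n\times n}_{\rm sym}.
\]
The stiffness tensor $\bC$ is of class $C^1$, symmetric, bounded and uniformly positive definite on symmetric matrices, and
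\[
(1+|c|)|\bC_{,c}|+|\bC_{,z}|\le C,\qquad \bC_{,z}\ge0 .
\]
In particular,
\begin{equation}\label{eq:growth}
(1+|c|)|W_{,c}|+|W_{,z}|\le C(1+|e|^2+c^2).
\end{equation}

We use three known facts.
\begin{itemize}
\item[(F1)] If $\int\phi_\ep(c_\ep)\dx\le C$ on a bounded Lipschitz domain, then a subsequence converges in $L^4$ to a $\{\pm1\}$-valued $BV$-function $c$. Every weak-star limit of $\phi_\ep(c_\ep)\dx$ dominates $\sigma\Hn\llcorner J_c$. See \cite{Mod87}.
\item[(F2)] Let $\di(\mathbf A(x)(e(u)-c\hat e))=0$ in $\Omega$, with $\mathbf A$ bounded, measurable and uniformly positive definite. There is $r_0\in(2,4]$, depending only on $n$ and these bounds, such that
\[
\|\nabla u\|_{L^r(U)}\le C_U(\|u\|_{H^1(\Omega)}+\|c\|_{L^r(\Omega)})\qquad\text{for }U\Subset\Omega,\ 2\le r\le r_0 .
\]
If $\mathbf A$ is continuous, this holds for all $r<\infty$, with a constant depending on the modulus of continuity. See \cite{Gar05,GM12}.
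\item[(F3)] A tight sequence of measurable maps $\gamma_k$ from $(0,T)$ to a Polish space has a subsequence generating a Young measure $(\mathbb P_t)$. For a.e.\ $t$, $\mathbb P_t$ is concentrated on the cluster points of $(\gamma_k(t))_k$. See \cite{Bal00}.
\end{itemize}
Finally, we assume one of the following conditions:
\begin{center}
(H1) $\bC$ is independent of $c$;\qquad (H2) $\bC$ is independent of $z$;\qquad (H3) $p>r_0/(r_0-2)$.
\end{center}
Case (H1) is that of \cite{HK15}, and (H2) is the Cahn--Larch\'e system with arbitrary stiffness contrast. We set $r:=4$ in case (H1) and $r:=r_0$ otherwise. Then either $W_{,z}=0$ or $r/2>p':=p/(p-1)$.

\section{Main results}\label{sec:main}
\subsection{Notion of weak solutions and convergence results}

\begin{definition}[Weak solution]\label{def:weak}
A weak solution of \eqref{eq:PDE} with $\rho=0$ and energy bound $E_\ep$ is a tuple $(c,u,z,\mu)$ with the following properties:
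\begin{itemize}
\item spaces:
\begin{align*}
&c\in L^\infty(0,T;H^1(\Omega))\cap H^1(0,T;H^1(\Omega)^*),\qquad \mu\in L^2(0,T;H^1(\Omega)),\\
&u\in L^\infty(0,T;H^1(\Omega;\R^n))\text{ with }u=b\text{ on }\Gamma_{\rm D},\\
&z\in L^\infty(0,T;W^{1,p}(\Omega))\cap H^1(0,T;L^2(\Omega))\text{ with }0\le z\le1,\ z_t\le0;
\end{align*}
\item for a.e.\ $t$ and all $\zeta\in H^1(\Omega)\cap L^\infty(\Omega)$:
\begin{align}
\langle c_t,\zeta\rangle&=-\int_\Omega m(c,z)\nabla\mu\cdot\nabla\zeta\dx,\label{eq:w1}\\
\int_\Omega\mu\zeta\dx&=\int_\Omega\big(\ep\nabla c\cdot\nabla\zeta+(\ep^{-1}\Psi'(c)+W_{,c})\zeta\big)\dx;\label{eq:w2}
\end{align}
\item for a.e.\ $t$ and all $\zeta\in H^1(\Omega;\R^n)$ vanishing on $\Gamma_{\rm D}$:
\begin{equation}\label{eq:w3}
\int_\Omega W_{,e}:e(\zeta)\dx=0;
\end{equation}
\item for all $\zeta\in L^\infty(0,T;W^{1,p}(\Omega))$, $\zeta\le0$, vanishing outside a compact subset of $\{z>0\}\subseteq\overline{\Omega_T}$:
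\begin{equation}\label{eq:w4}
0\le\int_{\Omega_T}\big(|\nabla z|^{p-2}\nabla z\cdot\nabla\zeta+(W_{,z}+f'(z)+z_t)\zeta\big)\dx\dt;
\end{equation}
\item for a.e.\ $t$, with $\mathcal D(0,t):=\int_0^t\int_\Omega(|z_t|^2+m(c,z)|\nabla\mu|^2)\dx\ds$:
\begin{equation}\label{eq:w5}
\int_\Omega\phi_\ep(c(t))\dx+\mathcal E_{\rm b}(t)+\mathcal D(0,t)\le E_\ep .
\end{equation}
\end{itemize}
It is called \emph{suitable} if, for a.e.\ $t$, the measure $\K=\K_\ep(c(t))\dx$ satisfies
\begin{equation}\label{eq:GT}
\int_\Omega\nabla\zeta:\mathrm d\K+\int_\Omega\big(\E:\nabla\zeta+W_{,z}\nabla z\cdot\zeta\big)\dx=\int_\Omega c\,\di(\mu\zeta)\dx\quad\text{for all }\zeta\in C_c^1(\Omega;\R^n).
\end{equation}
\end{definition}

\begin{remark}
Usually $E_\ep$ is the initial energy. Inequality \eqref{eq:w4} follows from the formulation in \cite{HK15}, because the multiplier for the constraint $z\ge0$ vanishes on $\{z>0\}$. Identity \eqref{eq:GT} results from domain variations, as in \cite{GK06}, and holds for all classical solutions. By Lemma \ref{lem:suitable}, \emph{every} weak solution is suitable if $n=2$, if (H1) holds, or if $r_0>3$. For existence at fixed $\ep$ in various settings we refer to \cite{Gar03,HK11,HK13,BHKS15}.
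\end{remark}

\begin{definition}[Weak solution of the sharp-interface system]\label{def:sharp}
A weak solution of the sharp-interface system with energy bound $E_0$ is a tuple $(c,u,z,\mu,\K)$ with the following properties:
\begin{itemize}
\item spaces: $c\in L^\infty(0,T;BV(\Omega;\{\pm1\}))\cap H^1(0,T;H^1(\Omega)^*)$, the functions $u,z,\mu$ are as in Definition \ref{def:weak}, and $(\K_t)$ is a weakly-star measurable family of matrix-valued measures on $\Omega$;
\item \eqref{eq:w1}, \eqref{eq:w3} and \eqref{eq:w4} hold;
\item Gibbs--Thomson law: for a.e.\ $t$, the pair $(\K_t,\mu(t))$ satisfies \eqref{eq:GT};
\item integrality: for a.e.\ $t$, $(\K_t,\mu(t))$ is the mean of a probability measure concentrated on pairs $(\K[V],\tilde\mu)$, where $V$ is an integral varifold compatible with $c(t)$, $\tilde\mu\in H^1(\Omega)$, and $(\K[V],\tilde\mu)$ itself satisfies \eqref{eq:GT};
\item for a.e.\ $t$:
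\begin{equation}\label{eq:sharpEI}
\tfrac1{n-1}\tr\K_t(\Omega)+\mathcal E_{\rm b}(t)+\mathcal D(0,t)\le E_0 .
\end{equation}
\end{itemize}
\end{definition}

\begin{remark}
By integrality, the first term in \eqref{eq:sharpEI} is at least $\sigma\Hn(J_{c(t)})$. If equality holds, then $\K_t=\sigma(I-\nu\otimes\nu)\Hn\llcorner J_{c(t)}$, and \eqref{eq:GT} is the usual weak form of \eqref{eq:GTclassical}.
\end{remark}

\begin{theorem}[Sharp-interface limit]\label{thm:main}
Let the assumptions of Section \ref{sec:ass} hold. Let $(c_\ep,u_\ep,z_\ep,\mu_\ep)$ be suitable weak solutions with $E_\ep\to E_0<\infty$, and assume that the mean values of $c_\ep(0)$ converge to a number in $(-1,1)$. Then there is a weak solution $(c,u,z,\mu,\K)$ of the sharp-interface system with energy bound $E_0$ such that, for a subsequence,
\begin{align*}
&c_\ep\to c\text{ in }C([0,T];L^2(\Omega)),&&z_\ep\to z\text{ in }C(\overline{\Omega_T}),\\
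&u_\ep\to u\text{ in }L^2(0,T;H^1(\Omega;\R^n)),&&\mu_\ep\to\mu\text{ weakly in }L^2(0,T;H^1(\Omega)),\\
&\K_\ep(c_\ep)\dx\dt\to\K_t\dt\text{ weakly-star},&&\xi_\ep(c_\ep)\to0\text{ in }L^1(0,T;L^1_\loc(\Omega)).
\end{align*}
\end{theorem}

For $\rho>0$, weak solutions are defined as in \cite{HK15}: one adds $\rho\langle u_{tt},\zeta\rangle$ to the left-hand side of \eqref{eq:w3} and $\frac\rho2\|u_t(t)\|_{L^2}^2$ to that of \eqref{eq:w5}.

\begin{corollary}[Vanishing inertia]\label{cor:inertia}
Assume {\rm(H1)} and fix $E>0$. There are numbers $\rho_0(\ep)>0$ such that Theorem \ref{thm:main} remains true for all weak solutions with $0<\rho\le\rho_0(\ep)$ and $E_\ep\le E$, the convergence of $u_\ep$ and $\mu_\ep$ being understood in the sense of distributions.
\end{corollary}

\subsection{Quantization of diffuse interfaces under stress}

The next theorem concerns a single time slice. It holds for all $n\ge2$ and makes no reference to elasticity.

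\begin{theorem}[Quantization]\label{thm:quant}
Let $U\subseteq\R^n$ be open and $q>1$. Let $c_\ep\in H^1(U)$ satisfy
\[
-\ep\Delta c_\ep+\ep^{-1}\Psi'(c_\ep)=F_\ep,\qquad \di\K_\ep(c_\ep)=\di S_\ep+g_\ep
\]
in the sense of distributions, where
\[
\int_U\phi_\ep(c_\ep)\dx+\|(1+|c_\ep|)F_\ep\|_{L^q(U)}+\|S_\ep\|_{L^q(U)}+\|g_\ep\|_{L^1(U)}\le\Lambda .
\]
Then $\xi_\ep(c_\ep)\to0$ in $L^1_\loc(U)$. For a subsequence, $c_\ep\to c$ in $L^1_\loc(U)$ and
\[
\phi_\ep(c_\ep)\dx\to\sigma\|V\|,\qquad \K_\ep(c_\ep)\dx\to\K[V]\qquad\text{weakly-star in }U,
\]
where $V$ is an integral varifold compatible with $c$.
\end{theorem}

The first variation of $V$ need not be a measure. The case in which it is square integrable leads to the following result. Let $U$ be bounded and define, for $c\in H^2(U)$,
\[
\mathcal F_\ep(c):=\int_U\Big(\phi_\ep(c)+\frac1\ep\big(\ep\Delta c-\ep^{-1}\Psi'(c)\big)^2\Big)\dx .
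\]

\begin{corollary}[Modified De Giorgi conjecture]\label{cor:DG}
Let $n\ge2$ and let $A\Subset U$ be open with $C^2$-boundary and mean curvature vector $H$. If $c_\ep\to2\chi_A-1$ in $L^1(U)$, then
\[
\liminf_{\ep\searrow0}\mathcal F_\ep(c_\ep)\ge\sigma\int_{\partial A}(1+|H|^2)\,\mathrm d\Hn .
\]
\end{corollary}

The matching upper bound is due to Bellettini and Paolini \cite{BP93}. The lower bound was proved in \cite{RS06} for $n=2,3$.

\section{Proof of the convergence theorems}\label{sec:proofs}
\subsection{Convergence proof for a single time slice}

Theorem \ref{thm:quant} is local, so we take $U$ to be a ball and assume $q<n/(n-1)$. The gradient of the Newtonian potential of $g_\ep\chi_U$ is bounded in $L^q(U)$. Adding it to $S_\ep$, we may assume $g_\ep=0$.

Throughout, $U'\Subset U''\Subset U$ are arbitrary open sets and $\ep$ is small. Constants $C$ may depend on these sets and on $n,q,\Lambda$. The exponent $\beta>0$ depends only on $n$ and $q$ and may decrease from line to line.

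Let $G>0$ be the decaying fundamental solution of $2-\Delta$ on $\R^n$, and put $\Gamma:=G+|\nabla G|$. Then $\int G=\frac12$, $\Gamma\in L^s(\R^n)$ for $1\le s<n/(n-1)$, and $\Gamma(y)\le Ce^{-|y|}$ for $|y|\ge1$. We write $G_\ep:=\ep^{-n}G(\cdot/\ep)$ and $\Gamma_\ep:=\ep^{-n}\Gamma(\cdot/\ep)$.

\begin{lemma}[Regularization]\label{lem:reg}
There are $w=w_\ep\in C^3(\R^n)$ and $\omega=\omega_\ep\in L^\infty(\R^n)$ such that, with $k:=-\ep^2\Delta w+\Psi'(w)$,
\begin{itemize}
\item[(i)] $|w|\le1$, \ $\ep|\nabla w|+\ep^2|\nabla^2w|\le C$, \ $|\omega|\le4$, \ $|k|+\ep|\nabla k|\le C\,\Gamma_\ep*|\omega|$;
\item[(ii)] $\|\omega\|_{L^q(U')}+\|k\|_{L^q(U')}+\|c_\ep-w\|_{L^q(U')}\le C\ep$;
\item[(iii)] the values of $\phi_\ep$, $\xi_\ep$ and $\K_\ep$ at $c_\ep$ and at $w$ differ by at most $C\ep^\beta$ in $L^1(U')$.
\end{itemize}
\end{lemma}

\begin{proof}
We write $c,F$ for $c_\ep,F_\ep$. Let $h(s):=2s-\Psi'(s)=3s-s^3$, so that $|h|\le2$ and $|h'|\le3$ on $[-1,1]$. Let $\bar c$ be the truncation of $c$ to $[-1,1]$, extended by zero outside $U$. Define
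\[
v:=G_\ep*h(\bar c),\qquad w:=G_\ep*h(v),\qquad \omega:=h(\bar c)-h(v).
\]
Then $|v|,|w|\le1$, $\ep|\nabla v|\le C$, $v\in C^{1,\alpha}$ and $w\in C^{3,\alpha}$ for $\alpha<1$. The bounds on the derivatives of $w$ follow by differentiating the convolution. Moreover, $k=h(v)-h(w)$ and $v-w=G_\ep*\omega$, so that
\begin{equation}\label{eq:vw}
|v-w|+\ep|\nabla(v-w)|\le\Gamma_\ep*|\omega| .
\end{equation}
This gives (i).

The difference $d:=c-v$ solves
\begin{equation}\label{eq:d}
(2-\ep^2\Delta)d+j=\ep F\quad\text{in }U,\qquad j:=h(\bar c)-h(c)=\sign(c)\,(|c|-1)_+^2(|c|+2).
\end{equation}
Since $|v|\le1$, we have $jd\ge(|c|-1)_+^4$ and $|\omega|\le3|d|$ in $U$. Kato's inequality yields $(2-\ep^2\Delta)|d|\le\ep|F|$. For $0\le\eta\in C_c^\infty(U)$ we obtain
\[
\eta|d|\le G_\ep*\big(\ep\eta|F|-2\ep^2\di(|d|\nabla\eta)+\ep^2|d|\Delta\eta\big).
\]
As $\|\nabla G_\ep\|_{L^1}\le C/\ep$ and $\|d\|_{L^4(U)}\le C$, it follows that $\|d\|_{L^q(U'')}\le C\ep$. Together with (i), \eqref{eq:vw} and the exponential decay of $\Gamma$, this proves (ii).

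Next we test \eqref{eq:d} with $\eta^2d/\ep$, where $\eta\in C_c^\infty(U'')$ equals $1$ on $U'$. This is justified by truncation, because $Fd$ and $jd$ are integrable. We find
\begin{align*}
\int_{U'}\Big(\ep|\nabla d|^2+\frac{d^2+(|c|-1)_+^4}{\ep}\Big)\dx
&\le C\ep+C\int_{U''}|F||d|\dx\\
&\le C\sqrt\ep+C\|(1+|c|)F\|_{L^q}\,\big|U''\cap\{|d|>\sqrt\ep\}\big|^{1-1/q}\le C\ep^\beta .
\end{align*}
By \eqref{eq:vw} and $|\omega|\le3|d|$, the same bound holds with $c-w$ in place of $d$. Finally,
\[
\big|\sqrt{\Psi(c)}-\sqrt{\Psi(w)}\big|\le C|c-w|+C(|c|-1)_+^2 .
\]
Now (iii) follows from the Cauchy--Schwarz inequality and the energy bound.
\end{proof}

From now on $\phi$, $\xi$, $\K$ denote $\phi_\ep(w)$, $\xi_\ep(w)$, $\K_\ep(w)$. By Lemma \ref{lem:reg} it suffices to prove the theorem for these. We have
\begin{equation}\label{eq:Y}
\di\K=\di Y,\qquad \|Y-S_\ep\|_{L^1(U')}\le C\ep^\beta,\qquad\text{where }Y:=S_\ep+\K-\K_\ep(c_\ep).
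\end{equation}

\begin{lemma}[Estimate of the discrepancy]\label{lem:disc}
For $0<\tau\le\frac12$,
\[
\int_{U'\cap\{|w|\ge1-\tau\}}\phi\dx\le C\tau,\qquad \int_{U'}\xi^+\dx\le C\ep^\beta .
\]
\end{lemma}

\begin{proof}
Let $\vartheta(s):=s-\sign s$ for $1-\tau\le|s|\le1$ and $\vartheta(s):=-\tau s/(1-\tau)$ for $|s|\le1-\tau$. Then $|\vartheta|\le\tau$, $\vartheta'\ge-2\tau$ and $\vartheta\Psi'\ge0$. For $|s|>1-\tau$ we have $\vartheta'=1$ and $\vartheta\Psi'\ge\Psi$. We test $-\ep\Delta w+\Psi'(w)/\ep=k/\ep$ with $\eta\,\vartheta(w)$, where $\eta\ge0$ is a cut-off function. Since $\|k\|_{L^1(U'')}\le C\ep$, the first estimate follows.

For the second estimate we use the variable $y=x/\ep$. Let $\delta>0$ be small and put
\[
\Psi_\delta(s):=\Psi(s)+\delta(2-s^2),\qquad P:=\tfrac12|\nabla w|^2-\Psi_\delta(w).
\]
We have $\Delta w=\Psi_\delta'(w)+2\delta w-k$ and $\nabla P=\nabla^2w\nabla w-\Psi_\delta'\nabla w$. A direct computation gives
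\[
\Delta P=|\nabla^2w|^2-(\Psi_\delta')^2+2\delta|\nabla w|^2-2\delta w\Psi_\delta'-\nabla w\cdot\nabla k+\Psi_\delta'k .
\]
Here $w\Psi'_\delta(w)\le0$. On $\{P>0\}$ we have $|\nabla w|^2>2\delta$ and
\[
|\nabla^2w|^2-(\Psi'_\delta)^2\ge-2|\Psi_\delta'|\,|\nabla P|/|\nabla w| .
\]
Therefore
\begin{equation}\label{eq:P}
\Delta P\ge4\delta^2-C\delta^{-1/2}|\nabla P|-C(|k|+|\nabla k|)\quad\text{on }\{P>0\}.
\end{equation}

Put $R:=\delta^{-3}$ and $L:=4(n+q)$. We call $y_0$ \emph{good} if $\int_{B_{2R}(y_0)}|\omega|^q\,\mathrm dy\le\delta^L$. In this case $\|\omega\|_{L^{n+q}(B_{2R}(y_0))}\le C\delta^4$. H\"older's inequality and Lemma \ref{lem:reg}(i) then give $|k|+|\nabla k|\le\delta^3$ on $B_R(y_0)$.

Suppose that $P(y_0)>0$ at a good point, and let $C_0$ be a uniform upper bound for $P$. Then $P-C_0|y-y_0|^2/R^2$ has a positive maximum inside $B_R(y_0)$. At the maximum point, $P>0$, $|\nabla P|\le C\delta^3$ and $\Delta P\le C\delta^6$. This contradicts \eqref{eq:P} for small $\delta$. Hence $\xi\le2\delta/\ep$ at good points.

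We return to the variable $x$ and suppose that $R\ep$ is small. By Fubini's theorem and Lemma \ref{lem:reg}(ii), the points of $U'$ which are not good have measure at most $C\delta^{-L-3n}\ep^q$. On them we use $\xi\le C/\ep$. The set $U'\cap\{|w|\le1-\tau\}$ has measure at most $C\ep/\tau^2$. Altogether,
\[
\int_{U'}\xi^+\dx\le C\big(\delta^{-L-3n}\ep^{q-1}+\delta\tau^{-2}+\tau\big).
\]
We conclude by choosing $\tau=\delta^{1/3}$ and $\delta$ a small positive power of $\ep$.
\end{proof}

We pass to a subsequence such that $c_\ep\to c$ as in (F1), $|S_\ep|\to\bar S$ weakly in $L^q(U)$, and, weakly-star in $U$,
\begin{align*}
&\lambda_\ep:=\phi\dx\to\lambda,&&\xi^-\dx\to\lambda^-,\\
&\ep\nabla w\otimes\nabla w\dx\to N\lambda,&&\phi\,\chi_{\{|w|\ge1-1/j\}}\dx\to\lambda^{j}\quad(j\ge2).
\end{align*}
Note that $\lambda^-\le\lambda$ and that $N$ is positive semidefinite. Fix a smooth non-increasing function $\varphi$ with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. For a measure $\pi$ set
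\[
\Theta_\pi(x,s):=s^{1-n}\int\varphi(|y-x|/s)\,\mathrm d\pi(y).
\]

\begin{lemma}[Density bounds and equipartition]\label{lem:dens}
We have $\lambda^-=0$. For $\lambda$-a.e.\ $x$, the limit $\lim_{s\searrow0}\Theta_\lambda(x,s)$ exists in $(0,\infty)$, and $s^{1-n}\int_{B_s(x)}\bar S\to0$.
\end{lemma}

\begin{proof}
Let $x\in U'$ and $s\le s_0:=\min\{1,\operatorname{dist}(U',\partial U'')\}$. We test \eqref{eq:Y} with $\zeta(y)=\varphi(\varrho/s)(y-x)$, where $\varrho=|y-x|$. This gives
\[
s\,\partial_s\Theta_{\lambda_\ep}=s^{1-n}\int\Big(-\varphi\,\xi+\frac\varrho s|\varphi'|\,\ep|\partial_\varrho w|^2-Y:\nabla\zeta\Big)\mathrm dy .
\]
With $D:=|Y|+\xi^+$ we obtain
\begin{equation}\label{eq:mono}
s\,\partial_s\Theta_{\lambda_\ep}(x,s)\ge s^{1-n}\int_{B_{s/2}(x)}\xi^-\,\mathrm dy-Cs^{1-n}\int_{B_s(x)}D\,\mathrm dy .
\end{equation}
For $x\in\operatorname{supp}\lambda_\ep$ we split $D$ at the height $s^{-1/2}$:
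\begin{equation}\label{eq:split}
s^{1-n}\int_{B_s(x)}D\le Cs^{1/2}+a(x,s)\,\Theta_{\lambda_\ep}(x,s),\qquad
a(x,s):=\frac{\int_{B_s(x)}(D-s^{-1/2})_+}{\lambda_\ep(B_{s/2}(x))}.
\end{equation}
Covering $B_s(y)$ by balls of radius $s/4$ shows that
\[
\int_{B_s(y)}\frac{\mathrm d\lambda_\ep(x)}{\lambda_\ep(B_{s/2}(x))}\le C(n).
\]
By Fubini's theorem, \eqref{eq:Y} and Lemma \ref{lem:disc}, we infer for $\ep\le s\le s_0$
\begin{equation}\label{eq:a}
\int_{U'}a(x,s)\,\mathrm d\lambda_\ep(x)\le C\int_{U''}(D-s^{-1/2})_+\le C\big(s^{(q-1)/2}+\ep^\beta\big)\le Cs^\beta .
\end{equation}

Fix $\tau\in(0,\frac12]$ and a small $s_\tau\le s_0$ with $s_\tau^\beta\le\tau$. Let $Z_\ep$ be the set of all $x\in U'\cap\operatorname{supp}\lambda_\ep$ with
\[
|w(x)|\le1-\tau\qquad\text{and}\qquad\int_\ep^{s_\tau}a(x,s)\,\frac{\mathrm ds}{s}\le1 .
\]
By \eqref{eq:a} and Lemma \ref{lem:disc}, $\lambda_\ep(U'\setminus Z_\ep)\le C\tau$. For $x\in Z_\ep$ and $\ep\le s_1\le s_2\le s_\tau$, Gronwall's lemma applied to \eqref{eq:mono} and \eqref{eq:split} yields
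\[
\Theta_{\lambda_\ep}(x,s_1)+\int_{s_1}^{s_2}s^{-n}\int_{B_{s/2}(x)}\xi^-\,\mathrm dy\ds\le C\Theta_{\lambda_\ep}(x,s_2)+Cs_2^{1/2}.
\]
Since $\ep|\nabla w|\le C$, we also have $\Theta_{\lambda_\ep}(x,\ep)\ge\tau^{n+2}/C$. If $s_\tau$ is small enough, it follows that there is $C_\tau$, independent of $\ep$, with
\begin{equation}\label{eq:bounds}
C_\tau^{-1}\le\Theta_{\lambda_\ep}(x,s)\le C_\tau\quad(\ep\le s\le s_\tau),\qquad
\int_\ep^{s_\tau}s^{-n}\int_{B_{s/2}(x)}\xi^-\,\mathrm dy\ds\le C_\tau .
\end{equation}

Let $Z$ be the closed set of all cluster points of sequences $x_\ep\in Z_\ep$. Then $\lambda(U'\setminus Z)\le C\tau$. By Fatou's lemma, the bounds \eqref{eq:bounds} pass to $\lambda$ and $\lambda^-$ at every $x\in Z$. As $\tau$ is arbitrary, the following holds for $\lambda$-a.e.\ $x$: the ratio $s^{1-n}\lambda(B_s(x))$ stays between two positive constants as $s\searrow0$, and $s^{-n}\lambda^-(B_{s/2}(x))$ is integrable near $s=0$. Hence the density of $\lambda^-$ with respect to $\lambda$ vanishes a.e., that is, $\lambda^-=0$.

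Finally, letting $\ep\searrow0$ in \eqref{eq:mono} gives
\[
\partial_s\Theta_\lambda(x,s)\ge-Cs^{-n}\int_{B_s(x)}\bar S .
\]
Estimates \eqref{eq:split} and \eqref{eq:a} hold for $\lambda$ and $\bar S$ in place of $\lambda_\ep$ and $D$, now for all $s\le s_0$. Since $\Theta_\lambda(x,\cdot)$ is bounded near $0$, the function $s^{-n}\int_{B_s(x)}\bar S$ is integrable near $s=0$ for $\lambda$-a.e.\ $x$. This implies both remaining claims.
\end{proof}

By Lemmas \ref{lem:disc} and \ref{lem:dens}, $\xi\to0$ in $L^1_\loc(U)$. Since every subsequence contains one as above, this holds for the whole sequence. Consequently $\tr N=1$ and $\K\dx\to(I-N)\lambda$.

\begin{lemma}[Rectifiability]\label{lem:rect}
There are a countably $(n-1)$-rectifiable set $M$ with normal $\nu$ and a function $\hat\theta>0$ such that $\lambda=\hat\theta\,\Hn\llcorner M$ and $N=\nu\otimes\nu$.
\end{lemma}

\begin{proof}
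Let $x$ be a Lebesgue point of $N$ with respect to $\lambda$ at which Lemma \ref{lem:dens} applies. Let $\lambda_0$ be a weak-star limit of the rescaled measures $s^{1-n}\lambda(x+s\,\cdot)$ along a sequence $s\searrow0$. Then $\Theta_{\lambda_0}(0,s)$ is a positive constant which does not depend on the sequence.

By \eqref{eq:Y}, $|\int(I-N):\nabla\zeta\,\mathrm d\lambda|\le\int\bar S|\nabla\zeta|$ for all test fields $\zeta$. After rescaling, Lemma \ref{lem:dens} gives $(I-N(x))\nabla\lambda_0=0$. Thus $\lambda_0$ is invariant under translations in the range of $I-N(x)$. It is not a multiple of Lebesgue measure, because $\Theta_{\lambda_0}(0,\cdot)$ is a positive constant. Hence $N(x)$ has the eigenvalue $1$. As $N(x)\ge0$ and $\tr N(x)=1$, we get $N(x)=\nu\otimes\nu$ for a unit vector $\nu$.

Therefore $\lambda_0$ is the product of $\Hn\llcorner\nu^\perp$ and a measure $\lambda'$ on $\R\nu$, and
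\[
\Theta_{\lambda_0}(0,s)=\int\Phi(t/s)\,\mathrm d\lambda'(t),\qquad \Phi(t):=\int_{\R^{n-1}}\varphi\big(\sqrt{|y'|^2+t^2}\big)\mathrm dy' .
\]
Letting $s\searrow0$ and $s\to\infty$ shows that $\lambda'(\{0\})=\lambda'(\R)$. So $\lambda$ has the approximate tangent plane $\nu^\perp$ at $x$, with a positive finite multiplicity. The claim follows from \cite[Theorem 11.8]{Sim83}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
By (F1), $J_c\subseteq M$ up to an $\Hn$-null set. It remains to show that $\hat\theta/\sigma$ is an integer of the correct parity.

\emph{Blow-up.} The densities $\mathrm d\lambda^j/\mathrm d\lambda$ decrease in $j$, and they tend to $0$ a.e.\ by Lemma \ref{lem:disc}. Hence $\lambda$-a.e.\ point $x$ has the following properties:
\begin{itemize}
\item it is as in the preceding proof;
\item all $\lambda^j$ are differentiable at $x$, with densities tending to $0$;
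\item the blow-up of $c$ at $x$ equals constants $c^\pm\in\{-1,1\}$ on the two sides of $\nu(x)^\perp$, with $c^+\ne c^-$ exactly if $x\in J_c$.
\end{itemize}
The last property is the structure theorem for sets of finite perimeter \cite[Section 3.5]{AFP00}.

Fix such a point and assume $\nu(x)=e_n$. Write $y=(y',y_n)$, let $B'_s$ denote balls in $\R^{n-1}$, and put $Q:=B'_1\times(-1,1)$. We rescale by $y\mapsto x+s_iy$ with $s_i\searrow0$, and choose $\ep_i$ small enough for each $i$. This gives functions $w_i$ with interface widths $\epsilon_i:=\ep_i/s_i\to0$. Their densities $\phi_i,\xi_i,\K_i$ satisfy $\di\K_i=\di Y_i$ and
\begin{gather}
\phi_i\,\mathrm dy\to\hat\theta\,\Hn\llcorner\{y_n=0\}\ \text{ weakly-star in }\R^n,\qquad w_i\to c^\pm\text{ in }L^1(Q\cap\{\pm y_n>0\}),\label{eq:b1}\\
\int_Q\big(|\xi_i|+\epsilon_i|\nabla'w_i|^2+|Y_i|\big)\mathrm dy\to0,\qquad
\limsup_{i\to\infty}\int_{Q\cap\{|w_i|\ge1-1/j\}}\phi_i\,\mathrm dy\le\alpha_j,\label{eq:b2}
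\end{gather}
where $\hat\theta=\hat\theta(x)$ and $\alpha_j\to0$. Moreover, $\epsilon_i|\nabla w_i|+\epsilon_i^2|\nabla^2w_i|\le C$.

\emph{The energy on normal lines is almost constant.} Choose $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac12,\frac12]$. Set
\[
f_i(y'):=\int_{-1}^1\eta(y_n)\,\phi_i(y',y_n)\,\mathrm dy_n .
\]
By \eqref{eq:b1}, $f_i\to\hat\theta$ in distributions on $B'_1$. For $\zeta=(\eta(y_n)\zeta'(y'),0)$ we have
\[
\K_i:\nabla\zeta=\eta\,\phi_i\di'\zeta'-\epsilon_i\eta\,\nabla'w_i\otimes\nabla'w_i:\nabla'\zeta'-\epsilon_i\eta'\,\partial_nw_i\,\nabla'w_i\cdot\zeta' .
\]
Thus \eqref{eq:b2} gives $\nabla f_i=\di X_i+b_i$ with $X_i,b_i\to0$ in $L^1(B'_1)$.

We claim that $f_i\to\hat\theta$ in measure on $B'_{1/2}$. After a sufficiently fine mollification we may assume that $f_i,X_i,b_i$ are smooth on $B'_{7/8}$. Let $\chi\in C_c^\infty(B'_{7/8})$ equal $1$ on $B'_{3/4}$. Let $\psi_i$ be the Newtonian potential in $\R^{n-1}$ of $\di\di(\chi X_i)+\di(\chi b_i)$. Then $\psi_i\to0$ in distributions. By the weak $L^1$-estimate for Calder\'on--Zygmund operators, also $\psi_i\to0$ locally in measure. The functions $f_i-\psi_i$ are harmonic in $B'_{3/4}$ and tend to $\hat\theta$ in distributions, hence locally uniformly. This proves the claim.

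\emph{Counting the transitions.} Fix $j$ and put $\tau:=1/j$. By Chebyshev's inequality, we can choose segments $\ell_i=\{y_i'\}\times(-1,1)$ with $y'_i\in B'_{1/2}$ such that
\begin{gather*}
f_i(y_i')\to\hat\theta,\qquad\limsup_{i\to\infty}\int_{\ell_i\cap\{|w_i|\ge1-\tau\}}\phi_i\le C\alpha_j,\\
\int_{\ell_i}\big(|\xi_i|+\epsilon_i|\nabla'w_i|^2+|w_i-c^\pm|\big)+\int_{\ell_i\cap\{|y_n|\ge1/4\}}\phi_i\to0 .
\end{gather*}
The function $P_i:=\frac12\epsilon_i^2|\partial_nw_i|^2-\Psi(w_i)$ has Lipschitz constant $C/\epsilon_i$, and $\int_{\ell_i}|P_i|=o(\epsilon_i)$. Hence $P_i\to0$ uniformly on $\ell_i$. In the same way, $\Psi(w_i)\to0$ uniformly on $\ell_i\cap\{|y_n|\ge\frac14\}$. On the two parts of this set, $w_i$ is therefore uniformly close to $c^+$ and $c^-$, respectively.

For large $i$ it follows that $\partial_nw_i\ne0$ wherever $|w_i|\le1-\tau$ on $\ell_i$. So $\ell_i\cap\{|w_i|<1-\tau\}$ consists of finitely many intervals in $\{|y_n|<\frac14\}$, and $w_i$ maps each of them monotonically onto $(-1+\tau,1-\tau)$. Their number $n_i$ is odd exactly if $c^+\ne c^-$. Since
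\[
0\le\phi_i-|\partial_nw_i|\sqrt{2\Psi(w_i)}\le\tfrac12\epsilon_i|\nabla'w_i|^2+|P_i|/\epsilon_i,
\]
we conclude that
\[
\limsup_{i\to\infty}\Big|\hat\theta-n_i\int_{-1+\tau}^{1-\tau}\sqrt{2\Psi}\ds\Big|\le C\alpha_j .
\]
Letting $j\to\infty$ shows that $\hat\theta/\sigma$ is an integer with the required parity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DG}]
We may assume that $\mathcal F_\ep(c_\ep)$ converges to a finite limit, and that $\ep^{-1}\|F_\ep\|_{L^2}^2$ converges to some $\mathcal W$. Then $(1+|c_\ep|)F_\ep$ is bounded in $L^{4/3}(U)$. Furthermore, $\di\K_\ep(c_\ep)=F_\ep\nabla c_\ep$ is bounded in $L^1(U)$. Thus Theorem \ref{thm:quant} applies with $S_\ep=0$. By equipartition and the Cauchy--Schwarz inequality,
\[
\Big|\int\nabla\zeta:\mathrm d\K[V]\Big|\le\mathcal W^{1/2}\Big(\sigma\int|\zeta|^2\,\mathrm d\|V\|\Big)^{1/2}\quad\text{for all }\zeta\in C_c^1(U;\R^n).
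\]
So $V$ has a generalized mean curvature $H_V$ with $\sigma\int|H_V|^2\,\mathrm d\|V\|\le\mathcal W$. The generalized mean curvature of an integral varifold agrees with the classical one $\|V\|$-a.e.\ on any $C^2$-hypersurface \cite{Sch09,Men13}. Since $\theta\ge1$ a.e.\ on $\partial A$, the claim follows.
\end{proof}

\subsection{Convergence proof for the evolution system}

\begin{lemma}[A priori estimates]\label{lem:apriori}
For weak solutions with bounded $E_\ep$, the following bounds hold uniformly in $\ep$:
\begin{itemize}
\item[(i)] $c_\ep$ in $L^\infty(0,T;L^4)\cap H^1(0,T;(H^1)^*)$, \ $u_\ep$ in $L^\infty(0,T;H^1)$, \ $\nabla\mu_\ep$ in $L^2(\Omega_T)$, \ and $z_\ep$ in $L^\infty(0,T;W^{1,p})\cap H^1(0,T;L^2)$;
\item[(ii)] $\nabla u_\ep$ in $L^\infty(0,T;L^r(U))$ for every $U\Subset\Omega$;
\item[(iii)] $\E_\ep$, $(1+|c_\ep|)W_{,c}$ and $W_{,z}$ in $L^\infty(0,T;L^{r/2}(U))$, and $W_{,z}\nabla z_\ep$ in $L^\infty(0,T;L^1(U))$.
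\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:w5}, \eqref{eq:w1} and Korn's inequality. Part (ii) is (F2). In case (H1) we use that the coefficients $\bC(z_\ep(t))$ are equicontinuous, since $p>n$. Part (iii) follows from (ii), \eqref{eq:growth} and the fact that $W_{,z}=0$ or $r/2>p'$.
\end{proof}

\begin{lemma}\label{lem:suitable}
If $r>n$, then every weak solution is suitable.
\end{lemma}

\begin{proof}
Fix $\ep$ and a time at which \eqref{eq:w2} and \eqref{eq:w3} hold. Since $\mu,\Psi'(c)\in L^2$ and $W_{,c}\in L^{r/2}_\loc$, we have $c\in W^{2,r/2}_\loc$. Thus $c$ is continuous. By (F2), $\nabla u\in L^s_\loc$ for all $s<\infty$, and then $c\in H^2_\loc$. Now $\nabla(\bC(c,z))\in L^s_\loc$ for some $s>2$, so difference quotients give $u\in H^2_\loc$. The chain rule yields
\[
\di\K_\ep(c)=(\mu-W_{,c})\nabla c,\qquad \di\E=W_{,c}\nabla c+W_{,z}\nabla z .
\]
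The sum of these identities is \eqref{eq:GT}.
\end{proof}

\begin{lemma}[Convergence properties]\label{lem:conv}
Under the assumptions of Theorem \ref{thm:main}, a subsequence of $(c_\ep,u_\ep,z_\ep,\mu_\ep)$ converges as stated there. Moreover, $u_\ep(t)\to u(t)$ in $H^1$ for a.e.\ $t$, and \eqref{eq:w3} holds in the limit.
\end{lemma}

\begin{proof}
The uniform convergence of $z_\ep$ follows from the Aubin--Lions lemma. By the Arzel\`a--Ascoli theorem, $c_\ep\to c$ in $C([0,T];(H^1)^*)$. The bound on $\int\phi_\ep(c_\ep(t))\dx$ holds for all $t$ by weak continuity. Applying (F1) along sequences $t_\ep\to t$, we obtain convergence in $C([0,T];L^4)$ and $c\in L^\infty(0,T;BV(\Omega;\{\pm1\}))$.

Let $u(t)$ be the unique solution of \eqref{eq:w3} for $c(t)$ and $z(t)$ with boundary values $b$. With $\bC_\ep:=\bC(c_\ep,z_\ep)$, we have at a.e.\ time
\[
\int_\Omega\bC_\ep e(u_\ep-u):e(u_\ep-u)\dx=-\int_\Omega\bC_\ep(e(u)-c_\ep\hat e):e(u_\ep-u)\dx .
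\]
The right-hand side tends to $0$, because $\bC_\ep(e(u)-c_\ep\hat e)\to W_{,e}(c,e(u),z)$ in $L^2$. This gives the convergence of $u_\ep$.

To bound the mean value $\bar\mu_\ep(t)$ we argue as in \cite{Che96}. By conservation of mass, $c(t)$ is not constant for any $t$. By compactness of $[0,T]$, there are finitely many fields $\zeta\in C_c^1(\Omega;\R^n)$ such that, for every $t$ and all small $\ep$, one of them satisfies $\int_\Omega c_\ep(t)\di\zeta\dx\ge1$. Inserting this field in \eqref{eq:GT} and using Lemma \ref{lem:apriori}, we find
\[
|\bar\mu_\ep(t)|\le C(1+\|\nabla\mu_\ep(t)\|_{L^2}).
\]
Hence $\mu_\ep$ is bounded in $L^2(0,T;H^1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We verify the properties in Definition \ref{def:sharp}.
\begin{itemize}
\item (Diffusion equation and balance of forces)\\
The mobilities are bounded and converge in measure, so \eqref{eq:w1} passes to the limit. Equation \eqref{eq:w3} was obtained in Lemma \ref{lem:conv}.

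\item (Gibbs--Thomson law and integrality)\\
Fix $t$ outside a null set, and consider any subsequence along which $\|\mu_\ep(t)\|_{H^1}$ is bounded. By \eqref{eq:w2} and \eqref{eq:GT}, $c_\ep(t)$ satisfies the equations of Theorem \ref{thm:quant} with
\[
F_\ep=\mu_\ep-W_{,c},\qquad S_\ep=\mu_\ep c_\ep I-\E_\ep,\qquad g_\ep=W_{,z}\nabla z_\ep-c_\ep\nabla\mu_\ep .
\]
By Lemma \ref{lem:apriori}, the required bounds hold on every $U\Subset\Omega$ with $q=\min\{r/2,4/3\}$. Hence $\xi_\ep(c_\ep(t))\to0$ in $L^1_\loc$. Along a further subsequence, $\K_\ep(c_\ep(t))\dx\to\K[V]$ for an integral varifold $V$ compatible with $c(t)$, and $\mu_\ep(t)\to\tilde\mu$ weakly in $H^1$.

By Lemmas \ref{lem:apriori} and \ref{lem:conv}, $\E_\ep(t)\to\E(t)$ in $L^1$ and $W_{,z}$ converges in $L^{p'}_\loc$. Also $\nabla z_\ep(t)\to\nabla z(t)$ weakly in $L^p$. Therefore $(\K[V],\tilde\mu)$ satisfies \eqref{eq:GT}.

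The set of times with $\|\mu_\ep(t)\|_{H^1}>L$ has measure at most $C/L^2$. By dominated convergence and the energy bound, it follows that $\xi_\ep(c_\ep)\to0$ in $L^1(0,T;L^1_\loc)$.

Now let $\mathcal B$ be a sufficiently large closed ball of matrix-valued measures on $\Omega$, with the weak-star topology. The maps
\[
t\mapsto\big(\K_\ep(c_\ep(t))\dx,\ \mu_\ep(t),\ \|\mu_\ep(t)\|_{H^1}\big)\in\mathcal B\times L^2(\Omega)\times\R
\]
form a tight and uniformly integrable sequence. Let $(\mathbb P_t)$ be a Young measure as in (F3). The means of its first two components are the weak limits $\K_t$ and $\mu(t)$. By what we have just shown, the first two components of every cluster point at time $t$ form a pair $(\K[V],\tilde\mu)$ as in Definition \ref{def:sharp}. This proves integrality. Since \eqref{eq:GT} is affine in $(\K,\mu)$, it also holds for the mean $(\K_t,\mu(t))$.

\item (Variational inequality for $z$)\\
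Let $\eta\ge0$ be smooth with compact support in $\{z>0\}$, and put $\delta_\ep:=\|z_\ep-z\|_{L^\infty}$. For small $\ep$, the function $\zeta=-\eta(z_\ep-z+\delta_\ep)$ is admissible in \eqref{eq:w4}, and $|\zeta|\le C\delta_\ep$. Hence
\[
\limsup_{\ep\searrow0}\int_{\Omega_T}\eta\,|\nabla z_\ep|^{p-2}\nabla z_\ep\cdot\nabla(z_\ep-z)\dx\dt\le0 .
\]
By monotonicity, $\nabla z_\ep\to\nabla z$ in $L^p$ on compact subsets of $\{z>0\}$; compare \cite{HK11}. A test function admissible for $z$ is admissible for $z_\ep$ when $\ep$ is small. Since $W_{,z}$ converges in $L^1(\Omega_T)$, inequality \eqref{eq:w4} passes to the limit.

\item (Energy inequality)\\
As the discrepancy vanishes, $\phi_\ep(c_\ep)\dx\dt\to\frac1{n-1}\tr\K_t\dt$ weakly-star. We integrate \eqref{eq:w5} over an arbitrary time interval and use weak lower semicontinuity. This gives \eqref{eq:sharpEI} for a.e.\ $t$.\qedhere
\end{itemize}
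\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inertia}]
Fix $\ep$ and consider a sequence of weak solutions with $\rho\searrow0$ and energy bounds at most $E$. The energy inequality bounds $\sqrt\rho\,u_t$ in $L^\infty(0,T;L^2)$ and $c$ in $L^\infty(0,T;H^1)$, and it gives the bounds of Lemma \ref{lem:apriori}(i). Testing \eqref{eq:w2} with $1$ bounds $\mu$ in $L^2(0,T;H^1)$.

Along a subsequence, the energy bounds converge, $c$ converges in $C([0,T];L^4)$, $z$ converges uniformly, and $u$ and $\mu$ converge weakly. Under (H1), $W_{,c}$ is bounded in $L^\infty(0,T;L^2)$. Testing \eqref{eq:w2} with the difference between $c$ and its limit shows that $c$ also converges in $L^2(0,T;H^1)$.

Since $W_{,c}$ and $W_{,e}$ are affine in $e$, the limit satisfies \eqref{eq:w1}--\eqref{eq:w3}. Inequalities \eqref{eq:w4} and \eqref{eq:w5} follow as in the previous proof, with the convexity of $W_{,z}$ and $W$ in $e$ replacing the strong convergence of the strain. So the limit is a weak solution with $\rho=0$. It is suitable by Lemma \ref{lem:suitable}.

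Arguing by contradiction, we obtain $\rho_0(\ep)>0$ with the following property. For every weak solution with $\rho\le\rho_0(\ep)$ there is a suitable weak solution with $\rho=0$ whose distance from it is at most $\ep$. Here we measure $c$ in $C([0,T];L^4)$, $z$ in $C(\overline{\Omega_T})$, the densities $\xi_\ep(c)$ and $\K_\ep(c)$ in $L^1(\Omega_T)$, $u$ and $\mu$ in $H^{-1}(\Omega_T)$, and the energy bounds in $\R$. Theorem \ref{thm:main}, applied to these solutions with $\rho=0$, proves the claim.
\end{proof}

\end{document}
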